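\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rk}{\operatorname{relrk}}
\newcommand{\st}{\operatorname{sites}}
\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\eps}{\varepsilon}

\title{An Optimal Depth Hierarchy for Set-Multilinear\\ and Multilinear Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cost of removing one layer of product gates from a set-multilinear or multilinear formula. Over any field and for every $\Delta$, we give an explicit polynomial in $N$ variables that has a set-multilinear formula of size $O(N)$ and product-depth $\Delta+1$, but whose syntactically multilinear circuits of product-depth $\Delta$ have size $\exp(\Omega(N^{1/\Delta}))$. The implied constants are absolute, and there is a matching upper bound for every formula of this size and depth.

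This answers the question of Kush and Saraf (CCC 2022) about exponential separations between successive set-multilinear depths. It also sharpens the multilinear separation $\exp(N^{\Omega(1/\Delta)})$ of Chillara, Engels, Limaye and Srinivasan (FOCS 2018) to the correct exponent.

The same method applies to iterated matrix multiplication. For $2\le d\le n^{1/4}$ and $\Delta\ge2$, set-multilinear circuits of product-depth $\Delta$ for $\IMM_{n,d}$ have size $\exp(\Omega((d\log^2 n)^{1/\Delta}))$. For every fixed $\Delta$, this improves the bound $(\log n)^{\Omega(\Delta d^{1/\Delta})}$ of Tavenas, Limaye and Srinivasan (STOC 2022). For $\Delta=2$ it is the optimal $n^{\Omega(\sqrt d)}$, over every field. We do not obtain the conjectured optimal bounds for $\IMM_{n,d}$ at larger or unbounded depth.
\end{abstract}

\newpage

\section{Introduction}\label{sec:intro}

\paragraph{Background.}
An \emph{algebraic circuit} builds a polynomial from variables and field constants, using gates that take linear combinations and gates that take products. Fan-in is unbounded. The \emph{size} is the number of nodes, and the \emph{product-depth} is the largest number of product gates on a path. A \emph{formula} is a circuit whose graph is a tree.

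A circuit is \emph{multilinear} if each gate computes a multilinear polynomial. It is \emph{syntactically multilinear} if no variable occurs below two different inputs of a product gate. The two notions coincide for formulas \cite{Raz09}. When the variables are partitioned into blocks, a circuit is \emph{set-multilinear} if every gate has an associated set of blocks, and each of its monomials consists of one variable from each of these blocks. After deleting gates that compute zero and summands that cancel, we may assume that the inputs of a sum gate have the same set of blocks, and that the inputs of a product gate have disjoint sets. In particular, a set-multilinear circuit can be taken to be syntactically multilinear.

Lower bounds for these models go back to Nisan and Wigderson \cite{NW97} and Raz \cite{Raz09}. They were the route by which Limaye, Srinivasan and Tavenas \cite{LST21} proved super-polynomial lower bounds for general circuits of constant depth.

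\paragraph{Depth hierarchies.}
How much can one extra layer of product gates save? Raz and Yehudayoff \cite{RY09} proved a quasi-polynomial separation between successive constant depths of multilinear circuits. Kayal, Nair and Saha \cite{KNS20} proved an exponential separation between product-depths $2$ and $1$. Chillara, Engels, Limaye and Srinivasan \cite{CELS18} then gave, for every $\Delta=o(\log N/\log\log N)$, a multilinear formula of size $O(N)$ and product-depth $\Delta+1$ that needs size $\exp(N^{\Omega(1/\Delta)})$ at product-depth $\Delta$. Their result is tight up to the constant in the second exponent.

A set-multilinear hierarchy asks for more on the upper bound side, since the small formula must itself be set-multilinear. A quasi-polynomial separation of this kind appears in \cite{LST21}, and Kush and Saraf \cite{KS22} asked for an exponential one.

\paragraph{Iterated matrix multiplication in large degree.}
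Let $\IMM_{n,d}$ be the top left entry of a product of $d$ matrices of distinct variables, each of dimension $n\times n$. Divide and conquer computes it by a set-multilinear circuit of product-depth $\Delta$ and size $n^{O(d^{1/\Delta})}$.

When $d$ is polynomially related to $n$, lower bounds of this order are known at constant depth for other polynomials. They were proved for the Nisan--Wigderson polynomial in \cite{KS22}, and for a polynomial with small set-multilinear branching programs in \cite{KS23}. For $\IMM_{n,d}$ itself, Tavenas, Limaye and Srinivasan \cite{TLS22} proved the formula lower bound $(\log n)^{\Omega(\Delta d^{1/\Delta})}$. Closing this gap is the first problem listed in \cite{KS22}. A recent paper of OpenAI \cite{OAI26a} closes it for $\Delta=2$ in characteristic zero, by showing that even homogeneous depth-five circuits for $\IMM_{n,n}$ need size $n^{\Omega(\sqrt n)}$.

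\paragraph{Our Results.}
All our results hold over every field, and all implied constants are absolute. In particular, they do not depend on $\Delta$.

\begin{theorem}\label{thm-intro:hier}
For all integers $\Delta\ge1$ and $G\ge4$, there is an explicit polynomial $P_{\Delta,G}$ in $N=\Theta((2G)^\Delta)$ variables such that:
\begin{enumerate}
\item $P_{\Delta,G}$ has a set-multilinear formula of product-depth $\Delta+1$ and size $O(N)$;
\item every syntactically multilinear circuit of product-depth $\Delta$ for $P_{\Delta,G}$ has size $\exp(\Omega(N^{1/\Delta}))$.
\end{enumerate}
\end{theorem}

No other formula can give a larger separation. An upper bound of the following shape was already noted in \cite{CELS18}. Appendix \ref{app:upper} has a short proof of the precise form that we need.

\begin{theorem}\label{thm-intro:upper}
A syntactically multilinear formula of size $N$ and product-depth $\Delta+1$ has an equivalent syntactically multilinear circuit of product-depth $\Delta$ and size $O(N\cdot 2^{N^{1/\Delta}})$. If the formula is set-multilinear, so is the circuit.
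\end{theorem}

Thus the worst-case cost of removing a layer is $\exp(\Theta(N^{1/\Delta}))$ whenever $N^{1/\Delta}\ge\log N$. It is super-polynomial exactly when $N^{1/\Delta}=\omega(\log N)$.

\begin{remark}
The lower bound in Theorem \ref{thm-intro:hier} applies as stated to set-multilinear circuits and to multilinear formulas. A multilinear circuit of size $s$ that is not syntactically multilinear can be unfolded into a multilinear formula of size $s^{O(\Delta)}$. For such circuits the bound is therefore $\exp(\Omega(N^{1/\Delta}/\Delta))$.
\end{remark}

Our second lower bound concerns iterated matrix multiplication.

\begin{theorem}\label{thm-intro:imm}
Let $\Delta\ge2$ and $2\le d\le n^{1/4}$. Every set-multilinear circuit of product-depth $\Delta$ for $\IMM_{n,d}$ has size
\[
\exp\Big(\Omega\big((d\log^2 n)^{1/\Delta}\big)\Big).
\]
\end{theorem}

For $\Delta=2$ this is $n^{\Omega(\sqrt d)}$, which is optimal. In this case our model is more restricted than that of \cite{OAI26a}, but there is no condition on the characteristic. For fixed $\Delta\ge3$, the theorem raises the factor multiplying $d^{1/\Delta}$ in the exponent from $\log\log n$ to $(\log n)^{2/\Delta}$. The conjectured factor is $\log n$, so here we fall short of a full answer to the question in \cite{KS22}.

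\paragraph{Other Related Work.}
Chillara, Limaye and Srinivasan \cite{CLS19} proved tight bounds for low-depth multilinear formulas multiplying $2\times2$ matrices. Super-polynomial lower bounds for general circuits have recently been announced \cite{Cla26,OAI26b}; see \cite{Raz26} for an account. Those bounds are quasi-polynomial, whereas the bounds here are exponential and concern restricted models. We do not use them.

\paragraph{Proof overview.}
We use the rank of a coefficient matrix \cite{NW97,Raz09}, normalized as in \cite{LST21}. Each variable is assigned to the rows or to the columns, and a product has small rank if many of its factors are unbalanced between the two. As in \cite{RY09,DMPY12,CELS18}, the assignment comes from a random restriction under which the hard polynomial becomes a product over the edges of a matching.

Our matching is built on a tree of branching $G$ whose leaves are the variables. Each node matches one random pair of leaves below it. There is just one such edge per node, so a formula following the tree pays only a sum of fan-in two for it.

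Choose one size threshold for each of the $\Delta+1$ levels of the tree. A circuit with $\Delta$ layers of products has to pass two thresholds in one step. It then breaks a set as large as a quarter of a node into pieces no larger than a quarter of one of its children. We show that, whatever these pieces are, their total imbalance is $\Omega(G)$ except with probability $2^{-\Omega(G)}$. The analysis looks at the edges of just one level, so no loss accumulates over the levels. This is what gives the exponent $1/\Delta$.

For $\IMM_{n,d}$ we use the random matching only above the two lowest levels. Those two levels are handled by blocks of slightly different sizes, as in \cite{LST21}, and each gains a factor of $\log n$. Block sizes that are powers of two would limit the degree. We allow arbitrary integer sizes by converting between two bases with a small carried state, an idea from succinct data structures \cite{DPT10}.

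\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two, and $\eps=10^{-6}$ throughout.

For integers $K\ge3$, $G\ge4$ and $h\ge0$, let $T(K,G,h)$ be the following ordered tree. The root has height $h$. A node of height $j\ge1$ has $G$ children of height $j-1$. A node of height $0$, called a \emph{bottom node}, has $K$ children, which are leaves. We number the leaves from left to right, and put
\[
\theta_j=KG^j/4 .
\]
So there are $4\theta_j$ leaves below a node of height $j$.

\begin{definition}[The hard polynomial]\label{def:P}
Take the tree $T(33,G,\Delta)$. Each leaf $\ell$ has a block $\{x_{\ell,0},x_{\ell,1}\}$. Each bottom node $v$ has a block
\[
\{y_{v,\beta,\alpha}:\beta\in\{0,1\}^{\Delta-1},\ \alpha\in\{0,1\}^{33}\},
\]
where the coordinates of $\alpha$ are indexed by the children of $v$. For a node $v$ of height $j<\Delta$ and a string $\beta\in\{0,1\}^{\Delta-1-j}$, define
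\[
Q_{v,\beta}=
\begin{cases}
\displaystyle\sum_{\alpha}y_{v,\beta,\alpha}\prod_{\ell\text{ child of }v}x_{\ell,\alpha_\ell}&\text{if }j=0,\\[3ex]
\displaystyle\prod_{c\text{ child of }v}Q_{c,\beta0}+\prod_{c\text{ child of }v}Q_{c,\beta1}&\text{if }j\ge1.
\end{cases}
\]
Let $P_{\Delta,G}$ be the product of $Q_{c,\emptyset}$ over the children $c$ of the root, where $\emptyset$ is the empty string.
\end{definition}

The definition is itself a set-multilinear formula of product-depth $\Delta+1$. Its size and its number of variables are both $\Theta((2G)^\Delta)$. This proves the first part of Theorem \ref{thm-intro:hier}.

We state the rank measure in a form that covers both of our applications. A \emph{site} is a group of variables. It will be either a single variable or a whole block.

\begin{definition}[Relative rank, after \cite{LST21}]
Suppose each site $\ell\in[d]$ has a finite set $B_\ell$ of monomials in its own variables, identified with a product set $R_\ell\times C_\ell$. The \emph{weight} of the site is $w_\ell=\log|R_\ell|-\log|C_\ell|$, and we write $w_S=\sum_{\ell\in S}w_\ell$.

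For $S\subseteq[d]$, let $V_S$ be the span of the products $\prod_{\ell\in S}m_\ell$ with $m_\ell\in B_\ell$. The coefficients of $f\in V_S$ form a matrix $M_S(f)$ with rows indexed by $\prod_{\ell\in S}R_\ell$ and columns indexed by $\prod_{\ell\in S}C_\ell$. Put
\[
\rk_S(f)=\frac{\operatorname{rank}M_S(f)}{\sqrt{\prod_{\ell\in S}|B_\ell|}} .
\]
\end{definition}

\begin{claim}[\cite{LST21}]\label{clm:props}
\begin{enumerate}
\item (Imbalance) For $f\in V_S$, we have $\rk_S(f)\le2^{-|w_S|/2}\le1$.
\item (Sub-additivity) For $f,g\in V_S$, we have $\rk_S(f+g)\le\rk_S(f)+\rk_S(g)$.
\item (Multiplicativity) For disjoint $S,S'$, $f\in V_S$ and $g\in V_{S'}$, we have $\rk_{S\cup S'}(fg)=\rk_S(f)\rk_{S'}(g)$.
\end{enumerate}
\end{claim}

These hold because rank is at most the smaller dimension, is sub-additive, and multiplies under Kronecker products.

\begin{definition}[The random matching]\label{def:matching}
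Every node of $T(K,G,h)$ of height $0,\dots,h-1$ independently chooses a uniformly random ordering of its children. The \emph{port} of a leaf is the leaf itself. The port of a node of height less than $h$ is the port of its last child in the chosen ordering. The \emph{edge} of such a node joins the ports of its first and second children.

For each edge, toss an independent fair coin to label one end $+1$ and the other $-1$. Label all remaining leaves $0$, and call the resulting vector $\xi$.
\end{definition}

A leaf used by the edge of $v$ is not the port of $v$, so it is not used higher up. The edges therefore form a matching. Every port is uniform among the leaves below its node. Hence the first end of the edge of $v$ is uniform among the leaves below $v$. Given the first end, the second is uniform among the leaves below the other children of $v$. Edges of different nodes of the same height are independent, since they depend on disjoint subtrees.

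\section{Main Result}\label{sec:main}

We first check that the hard polynomial has restrictions of full rank. In $T(33,G,\Delta)$, enlarge the matching of Definition \ref{def:matching} as follows. At each bottom node, also match the third child with the fourth, the fifth with the sixth, and so on up to the thirty-second, in the chosen ordering. Call the enlarged matching $E$. Every leaf that is not the port of a bottom node is matched.

Let site $\ell$ consist of the single variable $x_\ell=x_{\ell,1}$. If $\ell$ is matched, let $B_\ell=\{1,x_\ell\}$, and otherwise let $B_\ell=\{1\}$. Give the two ends of each edge of $E$ the weights $+1$ and $-1$. For the original edges, follow $\xi$. For the added edges, give $+1$ to the earlier child.

\begin{claim}\label{clm:full}
For every outcome of the random choices, one can substitute constants for all variables other than the matched $x_\ell$ so that $P_{\Delta,G}$ becomes
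\[
\prod_{\{\ell,\ell'\}\in E}(1+x_\ell x_{\ell'}).
\]
This polynomial has relative rank $1$.
\end{claim}
\begin{proof}
Expanding Definition \ref{def:P} gives
\[
P_{\Delta,G}=\sum_{b}\ \prod_{v\text{ bottom}}Q_{v,\beta(v)} .
\]
Here $b$ assigns a bit $b_z$ to every node $z$ of height $1,\dots,\Delta-1$, and $\beta(v)$ lists the bits of those ancestors of $v$ from the top down.

Set every $x_{\ell,0}$ to $1$ and every unmatched $x_\ell$ to $0$. Set $y_{v,\beta,\alpha}$ to $1$ if the following conditions hold, and to $0$ otherwise.
\begin{itemize}
\item $\alpha_\ell=\alpha_{\ell'}$ whenever two children $\ell,\ell'$ of $v$ are matched to each other.
\item If a child $\ell$ of $v$ is an end of the edge of a proper ancestor $z$ of $v$, then $\alpha_\ell$ is the bit of $z$ in $\beta$.
\item $\alpha_\ell=0$ if $\ell$ is unmatched.
\end{itemize}
The surviving terms correspond to the choices of one bit for each edge of $E$. The term contains $x_\ell x_{\ell'}$ exactly when the bit of $\{\ell,\ell'\}$ is $1$. This gives the stated product, whose matrix is a Kronecker product of $2\times2$ identity matrices.
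\end{proof}

The next two lemmas are shared by both lower bounds. The first concerns a circuit $C$ of either of the following kinds.
\begin{itemize}
\item[(M)] $C$ is syntactically multilinear, and each site is a single variable.
\item[(S)] $C$ is set-multilinear, and each site is a block.
\end{itemize}
There may be variables that belong to no site; they will be replaced by constants. Write $\st(g)$ for the set of sites with a variable below the gate $g$. A polynomial is \emph{over $S$} if it involves no site outside $S$, and is multilinear in the sites of $S$ in case (M), or set-multilinear in them in case (S).

Fix thresholds $1\le\tau_1<\dots<\tau_\Delta<d$. A \emph{fragmented product} is a product $g_1\cdots g_q$, where $g_i$ is over $S_i$ and the \emph{parts} $S_1,\dots,S_q$ are disjoint with union $S$, that has one of the following types.
\begin{itemize}
\item Type $0$: $|S|>\tau_1$, and every $g_i$ has degree at most one.
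\item Type $j$, for $1\le j<\Delta$: $|S|>\tau_{j+1}$, and $|S_i|\le\tau_j$ for every $i$.
\end{itemize}
The following is a variant of the product decompositions in \cite{RY09,LST21}.

\begin{lemma}\label{lem:decomp}
Let $C$ be of kind (M) or (S), with size $s$ and product-depth at most $\Delta$, and suppose its output gate involves all $d$ sites. Then its output is a sum of at most $s^2$ terms $F\cdot F'$, where $F$ is a fragmented product over some set $S$, and $F'$ is over $[d]\setminus S$.
\end{lemma}
\begin{proof}
Every gate $g$ is a linear combination of the product gates and leaves $p$ that reach it through sum gates only. If $g$ is itself a product gate or a leaf, we take $p=g$. For each such pair, let $F_{g,p}$ be the polynomial $p$, written as a product over $\st(g)$. Its factors are the inputs of $p$, or $p$ itself if it is a leaf. Each site of $\st(g)\setminus\st(p)$ is a singleton part with factor $1$. There are no such sites in case (S). There are at most $s^2$ pairs $(g,p)$.

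We prove the following by induction on $j\in[\Delta]$. If $g$ has product-depth at most $j$ and $|\st(g)|>\tau_j$, then $g$ is a sum of terms $F_{g',p'}\cdot F'$, where $F_{g',p'}$ is fragmented, $\st(g')\subseteq\st(g)$, and $F'$ is over $\st(g)\setminus\st(g')$.

It suffices to treat each $p$ in the linear combination for $g$. If $j=1$, then $F_{g,p}$ has type $0$. Let $j\ge2$. If all parts of $F_{g,p}$ have size at most $\tau_{j-1}$, then it has type $j-1$. Otherwise $p$ is a product gate with an input $\tilde g$ such that $|\st(\tilde g)|>\tau_{j-1}$. This input has product-depth at most $j-1$. Apply the induction hypothesis to it, and multiply each $F'$ by the other inputs of $p$, whose sites are disjoint from $\st(\tilde g)$.

Finally, take $g$ to be the output gate and $j=\Delta$, and collect the terms that use the same pair $(g',p')$.
\end{proof}

The second lemma shows that the random matching unbalances any fixed collection of many small parts.

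\begin{lemma}\label{lem:imbalance}
Let $0\le j<h$. Let $S_1,\dots,S_q$ be disjoint sets of leaves of $T(K,G,h)$, each of size at most $\theta_j$, with total size at least $\theta_{j+1}/2$. Let $w=u+\xi$, where the real vector $u$ may depend on the random orderings but not on the coins. Then
\[
\Pr\Big[\sum_{i=1}^q|w_{S_i}|<\eps G\Big]\le2^{1-\eps G}.
\]
\end{lemma}
\begin{proof}
As in \cite{KS22}, we first merge the parts into sets of comparable size. Add parts to a group until its size exceeds $\theta_j$, and then start a new group. Each completed group has size in $(\theta_j,2\theta_j]$, and at most $\theta_j$ leaves are left over. So we obtain groups $A_1,\dots,A_m$ with
\[
m\ge\frac{G\theta_j/2-\theta_j}{2\theta_j}\ge\frac G8 .
\]
By the triangle inequality, $\sum_i|w_{S_i}|\ge\sum_i|w_{A_i}|$. Call a group \emph{cut} if it contains exactly one end of the edge of some node of height $j$.

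\begin{claim}\label{clm:cut}
With probability at least $1-e^{-m/50}$ over the orderings, at least $m/1000$ groups are cut.
\end{claim}
\begin{proof}
Fix a collection of at least $m/2$ groups, and let $U$ be their union. For a node $v$ of height $j$, let $\pi_v$ be the fraction of its leaves that lie in $U$. Then
\[
\sum_v\pi_v=\frac{|U|}{4\theta_j}\ge\frac m8 .
\]
The first end of the edge of $v$ lies in $U$ with probability $\pi_v$. Since $v$ has at least three children, the second end is then uniform over at least $\frac23\cdot4\theta_j$ leaves. At most $2\theta_j$ of these lie in the group of the first end. So, with probability at least $\pi_v/4$, this edge cuts a group of the collection. By independence, the probability that no group of the collection is cut is at most
\[
\prod_v(1-\pi_v/4)\le e^{-m/32}.
\]
If fewer than $m/1000$ groups are cut, then the uncut groups form one of at most $(1000e)^{m/1000}\le e^{m/100}$ such collections. A union bound proves the claim, since $\frac1{32}-\frac1{100}>\frac1{50}$.
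\end{proof}

Fix orderings for which at least $m/1000$ groups are cut. This also fixes $u$. Form a multigraph with a vertex for each group and one further vertex for all other leaves. Its edges are the edges of the nodes of height $j$, with loops discarded. It has at least $m/1000$ non-isolated vertices, so it has a spanning forest with $r\ge m/2000$ edges.

Root each tree of the forest, using the further vertex as the root of its own tree. The $r$ non-root vertices are groups, and each has its own edge to its parent. List them so that children come before parents. Reveal all coins other than those of the forest edges. Then reveal the coins of the parent edges in the listed order.

When we reach a group $A$, every coin affecting $w_A$ is known except that of its parent edge. The two possible values of $w_A$ differ by $2$. Hence $|w_A|\ge1$ with conditional probability at least $1/2$. The number of groups with $|w_A|\ge1$ therefore stochastically dominates a binomial variable with parameters $r$ and $1/2$. By Hoeffding's inequality, it is at least $r/4\ge G/64000$ except with probability $e^{-r/8}$.

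The total failure probability is at most $e^{-G/400}+e^{-G/128000}\le2^{1-\eps G}$.
\end{proof}

We can now prove the lower bound of Theorem \ref{thm-intro:hier} in a precise form. That theorem follows because $N^{1/\Delta}=O(G)$, and because its assertion is trivial when $G$ is bounded.

\begin{theorem}\label{thm:hier}
If a syntactically multilinear circuit of size $s$ and product-depth $\Delta$ computes $P_{\Delta,G}$, then $s^2\ge2^{\eps G/2-1}$.
\end{theorem}
\begin{proof}
The circuit is of kind (M), with the $d=33G^\Delta$ sites $x_\ell$. Its output involves all of them. Apply Lemma \ref{lem:decomp} with $\tau_j=\theta_j$, noting that $\theta_\Delta=d/4$. The resulting decomposition does not depend on any random choice. Now apply the random substitution of Claim \ref{clm:full}. The weights have the form $u+\xi$ required by Lemma \ref{lem:imbalance}, where $u$ comes from the added edges.

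\begin{claim}\label{clm:each}
Let $F$ be a fixed fragmented product over $S$. After the substitution, $\rk_S(F)\le2^{-\eps G/2}$ except with probability at most $2^{1-\eps G}$.
\end{claim}
\begin{proof}
By Claim \ref{clm:props},
\begin{equation}\label{eq:parts}
\rk_S(F)=\prod_i\rk_{S_i}(g_i)\le2^{-\frac12\sum_i|w_{S_i}|}.
\end{equation}
If $F$ has type $j\ge1$, the claim follows from Lemma \ref{lem:imbalance}.

Suppose $F$ has type $0$, so that $|S|>\theta_1$. If the parts of size at most $\theta_0=33/4$ have total size at least $\theta_1/2$, apply Lemma \ref{lem:imbalance} to these parts with $j=0$.

Otherwise, the union $U$ of the parts of size at least $9$ satisfies $|U|>\theta_1/2>4G$. Any $z$ given leaves are all ports of bottom nodes with probability at most $33^{-z}$. So $U$ contains at least $|U|/2$ such ports with probability at most
\[
2^{|U|}\cdot33^{-|U|/2}\le2^{-|U|}\le2^{-4G}.
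\]
Outside this event, at least $|U|/2$ leaves of $U$ are matched. The matrix of a polynomial of degree at most one has rank at most $2$. If its part contains $z$ matched leaves, its relative rank is thus at most $2^{1-z/2}$. There are at most $|U|/9$ parts in $U$, and so
\[
\rk_S(F)\le2^{|U|/9-|U|/4}\le2^{-|U|/8}\le2^{-G/2}.\qedhere
\]
\end{proof}

Suppose that $s^2<2^{\eps G/2-1}$. By a union bound, some outcome satisfies the conclusion of Claim \ref{clm:each} for all the fragmented products in the decomposition. Each cofactor $F'$ has relative rank at most $1$. Claims \ref{clm:props} and \ref{clm:full} now give $1\le s^2\cdot2^{-\eps G/2}<1$, a contradiction.
\end{proof}

We turn to Theorem \ref{thm-intro:imm}. We may assume that $n$ exceeds an absolute constant. Put
\[
a=\lfloor n^{1/4}\rfloor,\qquad k=\log a,\qquad t=\left\lfloor\frac{(dk^2)^{1/\Delta}}{2k}\right\rfloor .
\]
If $t<10/\eps$, then $(d\log^2n)^{1/\Delta}=O(\log n)$. In that case the theorem holds because $\IMM_{n,d}$ depends on at least $n$ variables. Otherwise $tk=\Omega((d\log^2n)^{1/\Delta})$, and the theorem follows from the next statement.

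\begin{theorem}\label{thm:imm}
Let $\Delta\ge2$, $d\le a$, $k\ge4$ and $t\ge10/\eps$. If a set-multilinear circuit of size $s$ and product-depth $\Delta$ computes $\IMM_{n,d}$, then $s^2\ge2^{\eps tk/4}$.
\end{theorem}
\begin{proof}
Let $G=\lceil tk\rceil\le2tk$, $K=4t^2$ and $h=\Delta-2$. The number of leaves of $T(K,G,h)$ is
\[
D=4t^2G^{\Delta-2}\le(2tk)^\Delta/k^2\le d .
\]
The sites will be the first $D$ matrices. The remaining matrices will be set to the identity. We use the random matching of Definition \ref{def:matching}, with no added edges. It is empty when $\Delta=2$.

Let $b=\lfloor a^{1-1/(4t)}\rfloor$ and $\lambda=\log(a/b)$. We have $b\ge\sqrt a\ge\sqrt D\ge2t$. So rounding down changes $\log b$ by at most $\log(1+1/b)\le1/t\le k/(4t)$, which gives
\begin{equation}\label{eq:lambda}
\frac k{4t}\le\lambda\le\frac k{2t}.
\end{equation}

\begin{claim}\label{clm:imm-rank}
There is a fixed vector $u\in\{k,-(k-\lambda)\}^D$ with the following property. For every outcome of the random choices, we can replace the entries of the $\ell$th matrix, for each $\ell\in[D]$, by linear forms in a new block $B_\ell$ of weight $u_\ell+\xi_\ell$, so that $\IMM_{n,D}$ becomes a polynomial of relative rank at least $1/(2a^{3/2})$.
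\end{claim}
\begin{proof}
We describe a layered branching program. After step $\ell$, its state is an integer $\sigma$ with $0\le\sigma<M_\ell$, where $M_0=1$.
\begin{itemize}
\item If $M_{\ell-1}<ab$, then step $\ell$ is a \emph{row step}. Put $u_\ell=k$ and $M_\ell=aM_{\ell-1}$. For each symbol $0\le i<a$, there is a transition from $\sigma$ to $a\sigma+i$.
\item Otherwise it is a \emph{column step}. Put $u_\ell=-(k-\lambda)$ and $M_\ell=\lfloor M_{\ell-1}/b\rfloor$. Each $\sigma<bM_\ell$ has one transition, to $\lfloor\sigma/b\rfloor$, with symbol $\sigma\bmod b$. The other states have none.
\end{itemize}
The program accepts in the final state $0$. Throughout, $1\le M_\ell\le a^3$.

A path from the start is determined by its row symbols. By induction on $\ell$, the paths of length $\ell$ are also in bijection with the pairs consisting of an arbitrary string of column symbols for these steps and a state less than $M_\ell$. Suppose there are $p$ row steps and $q$ column steps. Then the $a^p\times b^q$ matrix of accepted strings has exactly one $1$ in each column and at most one in each row. Its rank is $b^q$.

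At a column step, $bM_\ell\ge M_{\ell-1}-b\ge(1-1/a)M_{\ell-1}$. Since $q\le a$,
\[
a^3\ge M_D\ge\frac{a^p}{b^q}\Big(1-\frac1a\Big)^q\ge\frac{a^p}{4b^q}.
\]
So the relative rank of this matrix is $\sqrt{b^q/a^p}\ge1/(2a^{3/2})$.

Next, give each matched site one extra bit. This bit belongs to the row label if $\xi_\ell=1$, and to the column label if $\xi_\ell=-1$. Let the program also check that the two bits of each edge agree, by remembering the first until it reads the second. This takes the Kronecker product of the matrix with an identity matrix, which leaves the relative rank unchanged.

At most one edge of each height crosses the gap between two consecutive leaves. Since $2^h\le D\le a$, the width is now at most $a^32^h\le a^4\le n$. Let $B_\ell$ have one variable for each label of site $\ell$, and let each transition carry the variable of its label. The transition matrices, padded with zeros and with the start and accepting states listed first, give the required substitution.
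\end{proof}

The circuit is of kind (S), with $D$ sites. Apply Lemma \ref{lem:decomp} with
\[
\tau_1=t,\qquad\tau_j=\theta_{j-2}=t^2G^{j-2}\quad(2\le j\le\Delta),
\]
noting that $\tau_\Delta=D/4$. Then apply the random substitution of Claim \ref{clm:imm-rank}, and let $w=u+\xi$.

\begin{claim}\label{clm:imm-each}
The parts of a fixed fragmented product satisfy $\sum_i|w_{S_i}|\ge\eps G$ except with probability at most $2^{1-\eps G}$.
\end{claim}
\begin{proof}
For type $j\ge2$, apply Lemma \ref{lem:imbalance} at height $j-2<h$.

For type $0$, each factor is computed without product gates, so by set-multilinearity its part has at most one site. There are more than $t$ sites, and each has $|w_\ell|\ge k-\lambda-1\ge k/4$. The sum is at least $tk/4\ge G/8$.

For type $1$, we have $|S|>t^2$ and $|S_i|\le t$. If $S_i$ contains $p$ row steps and $q$ column steps, then $u_{S_i}=(p-q)k+q\lambda$. When $p=q$, this equals $|S_i|\lambda/2$. When $p\ne q$, its absolute value is at least $k-t\lambda\ge k/2\ge|S_i|\lambda$, by \eqref{eq:lambda}. Summing over the parts and using \eqref{eq:lambda} again,
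\[
\sum_i|u_{S_i}|\ge\frac{|S|k}{8t}.
\]
Adding $\xi$ lowers this sum by at most the number of matched leaves in $S$. A matched leaf is the first, second or last child of its bottom node. So any $z$ given leaves are all matched with probability at most $(3/K)^z$. Take $z=\lceil|S|k/(16t)\rceil\ge G/32$. The probability that $S$ has at least $z$ matched leaves is at most
\[
\binom{|S|}{z}\Big(\frac3K\Big)^z\le\Big(\frac{3e|S|}{Kz}\Big)^z\le\Big(\frac{12e}{tk}\Big)^z\le2^{-G/32}.
\]
Outside this event, $\sum_i|w_{S_i}|\ge|S|k/(16t)\ge G/32$.
\end{proof}

If $s^2\ge2^{\eps G-1}$, we are done. Otherwise, a union bound gives an outcome for which the conclusion of Claim \ref{clm:imm-each} holds for every fragmented product in the decomposition. By \eqref{eq:parts} and Claims \ref{clm:props} and \ref{clm:imm-rank},
\[
\frac1{2a^{3/2}}\le s^2\cdot2^{-\eps G/2}.
\]
Hence $\log(s^2)\ge\eps tk/2-3k/2-1\ge\eps tk/4$, where the last step uses $\eps t\ge10$ and $k\ge4$.
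\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

The following questions are not settled here.

\begin{itemize}
\item Does $\IMM_{n,d}$ need set-multilinear circuits of size $n^{\Omega(d^{1/\Delta})}$ for fixed $\Delta\ge3$ and polynomially large $d$? Our proof gains a factor of $\log n$ at two of the $\Delta$ levels, and the full bound would need this gain at all of them. At unbounded depth, the corresponding question is whether set-multilinear formulas for $\IMM_{n,n}$ need size $n^{\Omega(\log n)}$.

\item Does Theorem \ref{thm-intro:hier} have an analogue, with the same exponent, for general circuits? The proof of Theorem \ref{thm-intro:upper} works for all formulas. The lower bound relies on each factor having a fixed set of variables, disjoint from those of the other factors. In a general circuit, every factor may involve every variable.

\item Theorem \ref{thm-intro:upper} starts from a formula. If one starts from a syntactically multilinear circuit of size $N$ and product-depth $\Delta+1$, can the cost of removing a layer exceed $\exp(O(N^{1/\Delta}))$, for fixed $\Delta$?
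\end{itemize}

\newpage
\appendix

\section{The Matching Upper Bound}\label{app:upper}

\begin{proof}[Proof of Theorem \ref{thm-intro:upper}]
Let $r=N^{1/\Delta}$. Call a subformula a \emph{term} if its root is a product gate or a leaf. Every subformula is a linear combination of disjoint terms. We show by induction on $j$ that a term of product-depth at most $j+1$ with at most $r^j$ leaves can be computed in product-depth at most $j$. Applying this with $j=\Delta$ to the terms at the top of the formula gives the required depth.

For $j=0$, the term has one leaf and computes a scalar multiple of it.

For $j\ge1$, a leaf needs no change, so consider a product $g_1\cdots g_q$. Write each $g_i$ as a linear combination of disjoint terms, all of product-depth at most $j$. Call one of these terms \emph{heavy} if it has more than $r^{j-1}$ leaves. There are fewer than $r$ heavy terms in total, and each is a product of subformulas of product-depth at most $j-1$.

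By induction, the other terms can be computed in product-depth at most $j-1$. Let $g_i'$ be their contribution to $g_i$, and let $t_i$ be the number of heavy terms of $g_i$. Expand $g_1\cdots g_q$ by choosing, for each $i$, either $g_i'$ or one heavy term. This gives a linear combination of at most
\[
\prod_i(1+t_i)\le2^{\sum_it_i}\le2^r
\]
products. In each product, replace the chosen heavy terms by their factors. It then becomes a single product gate whose inputs have product-depth at most $j-1$. This completes the induction.

Each product gate of the formula is processed at most once. Processing a gate of fan-in $q$ adds at most $2^r+q+1$ gates, since inputs are shared among the new products. The total size is therefore $O(N2^r)$.

Each new product takes its factors from disjoint subformulas that were already multiplied together. Hence syntactic multilinearity and set-multilinearity are both preserved.
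\end{proof}

\end{document}
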